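# Optimal-Rate Binary Codes for Computationally Unbounded Channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guruswami and Smith constructed efficient binary codes of optimal rate for adversarial channels that are computationally simple. We remove the computational restriction in two settings, using no shared randomness and no hardness assumptions.

For channels that read the codeword from left to right with unlimited time and memory, we give explicit polynomial-time codes that achieve capacity, for both unique and list decoding. The same construction gives unique decoding at rate approaching $1-H(p)$ against channels with linear space, for every $p<1/4$.

For completely arbitrary errors, we show that a Reed–Solomon code over a prime field, written in binary, reaches the list-decoding capacity $1-H(p)$ with list size and decoding time $\exp(n^{1-\Omega(1)})$.

## 1. Introduction

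A *stochastic code* has an encoder that uses private coins, unknown to the decoder. A *channel* maps a codeword $x\in\{0,1\}^n$ to a word $y$ by flipping at most $pn$ bits. It may depend on the code and on the message. Randomized channels are mixtures of deterministic ones, so we consider only the latter. A channel is

- *causal* if $y_i$ depends only on $x_1,\dots,x_i$;
- of *space $s$* if it is causal and retains only $s$ bits of state between steps;
- *$D$-delayed* if $x_i\oplus y_i$ depends only on $x_1,\dots,x_{i-D}$;
- *additive* if $x\oplus y$ does not depend on $x$.

Throughout, $H$ is the binary entropy function. "Explicit" means constructible in deterministic polynomial time and encodable in polynomial time.

### Previous results

**Bounded channels.** Guruswami and Smith [GS] gave explicit efficient codes of rate $1-H(p)-\varepsilon$ for additive channels, with failure probability $\exp(-\Omega(n/\log^2 n))$. They also gave Monte Carlo list-decodable codes of that rate for circuits of size $n^c$. They asked for a positive error exponent, for explicit codes for space-bounded channels, and for unique decoding beyond the Gilbert–Varshamov bound. They noted that the codes known to beat this bound on causal channels were neither explicit nor efficiently decodable.

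Kopparty, Shaltiel and Silbak [KSS] obtained explicit list-decodable codes for space $n^{\Omega(1)}$. Shaltiel and Silbak obtained unique decoding at rate $1-H(p)-\varepsilon$ for $p<1/4$, explicitly for space $n^{\Omega(1)}$ [SS1] and by a Monte Carlo construction for size $n^c$ [SS2]. These constructions rely on the channel being too weak to run the decoder.

**Causal channels.** The unique-decoding capacity is zero for $p\ge 1/4$. For $p<1/4$ it is
$$C(p)=(1-4p)\min_{0\le z\le p}\frac{1-H(z)}{1-4z}.$$
The converse is due to Dey, Jaggi, Langberg and Sarwate [DJLS]. Achievability is due to Chen, Jaggi and Langberg [CJL], whose formula becomes the one above on putting $z=\bar p/(1-4(p-\bar p))$. Their codes are random and take exponential time to decode. Efficient capacity-achieving codes are known for causal *erasures* [LKJLS] and for large alphabets [DJL]. To my knowledge none were known for bit flips.

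**Arbitrary channels.** Random codes of rate $1-H(p)-\varepsilon$ are list-decodable with lists of size $O(1/\varepsilon)$. Polynomial-time list decoding is known up to the Blokh–Zyablov bound [GR], well below capacity. Explicit constructions and efficient decoding at capacity are major open problems [KR]. I know of no earlier explicit family at capacity with list size $2^{o(n)}$, and of no family at all with decoding time $2^{o(n)}$.

### New results

**Theorem 1.** Fix $p\in(0,1/2)$ and $\varepsilon,\gamma>0$. There are constants $\delta>0$ and $L$ such that, for each row below, there is an explicit infinite family of stochastic binary codes with polynomial-time decoding. For every message and every channel in the class, decoding fails with probability at most $2^{-\delta n}$.

| | Channels | Range | Rate at least | Output |
|---|---|---|---|---|
| (a) | all causal | $p<1/2$ | $1-H(p)-\varepsilon$ | list of size $L$ |
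| (b) | all causal | $p<1/4$ | $C(p)-\varepsilon$ | one message |
| (c) | space $\delta n$ | $p<1/4$ | $1-H(p)-\varepsilon$ | one message |
| (d) | $\gamma n$-delayed, including additive | $p<1/2$ | $1-H(p)-\varepsilon$ | one message |

All four rates are optimal up to $\varepsilon$, by Shannon's converse and [DJLS].

**Theorem 2.** Fix $p\in(0,1/2)$ and $0<R<1-H(p)$. For a prime $q$, evaluate the polynomials over $\mathbb F_q$ of degree less than $\lceil Rq\rceil$ at all points of $\mathbb F_q$, and write each value with $b=\lceil\log_2 q\rceil$ bits. This binary code has length $n=qb$ and rate at least $R-o(1)$. Every Hamming ball of radius $pn$ contains at most
$$\exp\!\big(n^{H(p)/(1-R)}(\log n)^{O(1)}\big)$$
codewords, and a deterministic algorithm lists them within the same time bound.

The exponent $H(p)/(1-R)$ is below $1$ at every rate below capacity. A random subcode has constant list size and retains subexponential decoding (Corollary 10).

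**Limitations.** Theorem 2 does not settle polynomial-time list decoding against arbitrary channels. The constants in Theorem 1 are very large functions of $1/\varepsilon$.

Sections 2–4 prove Theorem 1. Section 5 is independent of them and proves Theorem 2.

## 2. The code for causal channels

Ordinary concatenation fails because the channel can put slightly too many errors in almost every inner block and none in the rest. We instead let the inner blocks grow. In each of $T$ rounds, the encoder merges the current blocks into random groups and sends fresh parity bits for each group. A causal channel cannot move errors it has already made, so the undecoded data is spread evenly over the new groups.

The grouping is neither hidden nor transmitted. Each group has only a constant number of possible compositions, and the decoder tries them all.

Write $\operatorname{dist}$ for relative Hamming distance. Let $\operatorname{cap}(e)=1-H(e)$ for $e\le1/2$, and $\operatorname{cap}(e)=0$ otherwise. This function is convex and nonincreasing. For $x,y\in\{0,1\}^\nu$, put
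$$I(x,y)=\nu\cdot\operatorname{cap}(\operatorname{dist}(x,y)).$$
Since $\binom{\nu}{j}\le 2^{\nu H(j/\nu)}$, for fixed $y$ and uniform $x$ we have
$$\mathbb E\,2^{I(x,y)}\le \nu+1. \tag{1}$$

### 2.1 Known ingredients

**(E) Expanders** [GG]. For every $\lambda>0$ there is a perfect square $B$ with the following property. For every perfect square $M$, there is an explicit $B$-regular multigraph on $M$ vertices whose normalized adjacency matrix has all nontrivial eigenvalues at most $\lambda$ in absolute value. One takes an even power of the 8-regular Margulis–Gabber–Galil graph.

**(O) Outer codes** [ST]. For every $\eta>0$ and $\ell$, there are an alphabet $\Sigma$, a constant $L$, and an explicit infinite family of codes in $\Sigma^N$ of rate at least $1-\eta$ with the following property. Given at most $\ell$ symbols for each coordinate, at most $L$ codewords miss these lists in at most $\eta N/2$ coordinates. These codewords can be found in polynomial time. The algorithm in [ST] is randomized, and repetition makes its failure probability exponentially small. See [FRW] for a deterministic alternative.

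**(D) Codes of large distance** [ABNNR]. For every $\eta>0$ there are an alphabet $\Gamma$ and an integer $c_\eta$ such that, whenever $N\ge c_\eta k$, there is an explicit code $\{0,1\}^k\to\Gamma^N$ of relative distance at least $1-\eta$. Arbitrary lengths are obtained by repetition and padding.

### 2.2 A random forest

Fix a rational $R\in(0,1)$, a number $\eta\in(0,1/36]$, and an integer $T$ with $e^{-\eta T}\le\eta/8$. In particular $\eta T\ge1$. Put $\lambda=\eta/(24T)$ and take $B$ from (E).

Let $M\ge\lambda^{-2}$ be a perfect square, which will tend to infinity. Take disjoint sets of *nodes* $V_0,\dots,V_T$ with $|V_t|=M_t=B^{T-t}M$. The nodes of $V_0$ are *leaves*, and the others are *internal*. Fix an ordering of the leaves.

For $t\ge1$, put an expander from (E) on $V_t$, and number the neighbours of each vertex by $\mathbb Z_B$, with multiplicity. Identify $V_{t-1}$ with $V_t\times\mathbb Z_B$. In round $t$, choose an independent uniform *shift* $\rho_i\in\mathbb Z_B$ for each $i\in V_t$. The parent of $(i,j)\in V_{t-1}$ is neighbour number $j+\rho_i$ of $i$. Every node of $V_t$ gets exactly $B$ children.

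**Lemma 3 (mixing).** Fix $g:V_{t-1}\to[0,1]$ with mean $\mu$. Let $\bar g(v)$ be the average of $g$ over the children of $v$. With probability at least $1-\exp(-2\lambda^2M_t)$ over the shifts of round $t$,
$$\frac1{M_t}\sum_{v\in V_t}|\bar g(v)-\mu|\le3\lambda .$$

*Proof.* Let $A$ be the normalized adjacency matrix, and let $h(i)$ be the average of $g(i,\cdot)$. Then $\mathbb E\bar g=Ah$, and the mean square of $Ah-\mu$ is at most $\lambda^2$.

Each $\bar g(v)$ is a sum of independent terms, one for each $i$, lying in $[0,A_{vi}]$. Its variance is therefore at most $\sum_iA_{vi}^2\le 1/M_t+\lambda^2\le2\lambda^2$. By Cauchy–Schwarz, the displayed average has expectation at most $\sqrt3\lambda<2\lambda$.

Changing one shift $\rho_i$ changes this average by at most $\sum_vA_{vi}/M_t=1/M_t$. McDiarmid's inequality completes the proof. ∎

A *candidate tree* is the tree formed by an internal node and its descendants under some choice of shifts. Each node has at most $B$ possible parents and at most $B^2$ possible children. Hence each node belongs to at most $K=K(B,T)$ candidate trees, and all candidate trees can be listed in polynomial time.

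Greedily colour the nodes so that distinct nodes of any candidate tree have distinct colours. The number of colours is bounded in terms of $B$ and $T$.

### 2.3 Inner maps

Let $w$ be a large constant, to be chosen below, such that $a=RTw$ is an integer. Each leaf will hold $a$ bits. Put
$$\theta=(R+\eta)Tw\ge a+w,\qquad S=c_\eta aB^T,\qquad Z=[S]\times\Gamma .$$
Note that $|Z|=O(w)$. For each level $t\ge1$ and each colour we will choose a map
$$\Phi:\{0,1\}^{aB^t}\times Z\to\{0,1\}^{wB^t}.$$
Write $\Phi_v$ for the map belonging to the level and colour of $v$.

Consider a candidate tree in which each internal node $v\in V_t$ carries two strings $x_v,y_v$ of length $wB^t$. Define the *deficit* of each node by
$$\Delta(\text{leaf})=\theta,\qquad \Delta(v)=\max\Big\{0,\ \sum_{v'\text{ child of }v}\Delta(v')-I(x_v,y_v)\Big\}. \tag{2}$$

For an assignment $u$ of $a$-bit values to the leaves, let $u_v$ be the ordered tuple of values below $v$. Call $u$ *plausible* for the tree and the strings $(y_v)$ if there are $z_v\in Z$ such that the strings $x_v=\Phi_v(u_v,z_v)$ give the root deficit zero.

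**Lemma 4.** There are constants $L_0$ and $J$, independent of $w$ and $M$, such that for all sufficiently large $w$ the maps can be chosen to satisfy the following.

1. For every candidate tree and all strings $(y_v)$, at most $L_0$ assignments are plausible.
2. For each map $\Phi$ and all strings $u,u',e$ of the appropriate lengths, at most $J$ values $z\in Z$ admit some $z'\ne z$ with
$$\operatorname{dist}\big(\Phi(u,z)\oplus e,\ \Phi(u',z')\big)<\tfrac12-\eta .$$

*Proof.* Choose all the maps independently and uniformly at random. We show that each property fails with probability tending to zero as $w\to\infty$.

*Property 1.* For a nonempty set $A$ of leaves of a tree, let $\operatorname{Anc}(A)$ be the set of internal nodes above at least one leaf of $A$. We claim that
$$\sum_{v\in\operatorname{Anc}(A)}I(x_v,y_v)\ge\theta|A|-\Delta(\text{root}). \tag{3}$$
For a tree consisting of one leaf, both sides are zero. In general, apply the claim inductively to the child subtrees that meet $A$. Since deficits are nonnegative, the left side is at least
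$$I(x_{\rm root},y_{\rm root})+\theta|A|-\sum_{v'\text{ child of root}}\Delta(v').$$
By (2), this is at least the right side.

Put $P=2TB^T+1$ and $L_0=(B^T)!\,P^{B^T}$. Suppose that more than $L_0$ assignments are plausible. View each as a set of (leaf, value) pairs. The Erdős–Rado sunflower lemma says that any family of more than $s!(P-1)^s$ sets of size $s$ contains $P$ sets whose pairwise intersections all coincide. We thus obtain $P$ plausible assignments and a nonempty set $A$ of leaves such that the assignments agree outside $A$ and are pairwise different at every leaf of $A$.

Fix the strings $y_v$, the set $A$, such a tuple of $P$ assignments, and values $z_v$ for each assignment. At every $v\in\operatorname{Anc}(A)$, the $P$ inputs to $\Phi_v$ are distinct. Different nodes use different maps. So all these outputs are independent and uniform.

If all $P$ root deficits vanish, then by (3) the corresponding values of $I$ sum to at least $P\theta|A|$. By (1) and Markov's inequality, this has probability at most $w^{O(1)}2^{-P\theta|A|}$.

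For the union bound, there are at most

- $2^{TwB^T}$ choices of the strings $y_v$;
- $2^{TwB^T}$ choices of the common values outside $A$;
- $2^{Pa|A|}$ choices of the values on $A$;
- $w^{O(1)}$ choices of $A$ and the values $z_v$.

The tree matters only through its colours and the order of its leaves, and the number of such patterns is bounded independently of $w$ and $M$. Since $\theta-a\ge w$, the total failure probability is at most $w^{O(1)}2^{2TwB^T-Pw}=w^{O(1)}2^{-w}$.

*Property 2.* Let $J$ be an even integer with $J\ge3TB^T/\eta^2$. Fix $u,u',e$. Form a graph on the inputs of $\Phi$ by joining $(u,z)$ to $(u',z')$ whenever $z\ne z'$ and the displayed inequality holds.

If the property fails, the graph has more than $J$ non-isolated vertices, so it contains a forest with $J/2$ edges. Along the edges of a fixed forest, the XORs of the values of $\Phi$ at the two endpoints are independent and uniform. By Hoeffding's inequality, each edge is present with probability at most $e^{-2\eta^2w}$.

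There are at most $|Z|^J$ forests and at most $2^{3TwB^T}$ triples $(u,u',e)$. So each map fails with probability at most $|Z|^J2^{3TwB^T}e^{-\eta^2wJ}$, which tends to zero. ∎

The maps have constant size and do not depend on $M$, so they can be found by exhaustive search.

### 2.4 The encoder

Take the outer code (O) with $\ell=KL_0$. This choice does not depend on $w$. Now choose $w$ large enough that Lemma 4 holds, $S\ge KJ/\eta$, and $\log_2|\Sigma|\le\eta a/2$.

Encode the message $m\in\{0,1\}^k$ with the outer code. Pack $\lfloor a/\log_2|\Sigma|\rfloor$ symbols into each leaf. Take $M$ to be the least square that provides enough leaves, and pad the remaining $o(1)$ fraction. This gives an assignment $u(m)$ to $V_0$.

Since $k\le aM_0$, we have $M_tS\ge c_\eta k$ for every $t$. So (D) provides codes $E_t:\{0,1\}^k\to\Gamma^{V_t\times[S]}$ of relative distance at least $1-\eta$.

In round $t=1,\dots,T$, the encoder does the following.

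1. It chooses the shifts of round $t$. These determine the tree below each $v\in V_t$.
2. For each $v\in V_t$, it chooses an independent uniform *seed* $s_v\in[S]$ and sends
$$x_v=\Phi_v\big(u(m)_v,\ (s_v,E_t(m)[v,s_v])\big).$$

The output of round $t$ is the *chunk* $x^t$, of length $wM_0$. Thus $n=TwM_0$. The rate is at least $(1-\eta)(1-\eta/2)R-o(1)$, which exceeds $R-2\eta$ for large $n$.

## 3. Two properties of the code

Let $y^t$ be the received version of chunk $t$, and put $e_t=\operatorname{dist}(x^t,y^t)$. "With high probability" means with probability $1-2^{-\Omega(n)}$, uniformly over messages and channels.

### 3.1 Any chunks with enough capacity suffice for list decoding

For $F\subseteq[T]$, define a list $\mathcal L_F$ of messages as follows.

1. In (2), replace $I(x_v,y_v)$ by zero at every level outside $F$.
2. For every candidate tree, find all assignments that are plausible under this rule. The replacement can only increase deficits, so there are at most $L_0$.
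3. For each leaf, collect the values these assignments give it. There are at most $KL_0=\ell$.
4. Unpack these values into lists of outer symbols, and apply (O).

Then $|\mathcal L_F|\le L$. The list is computable in polynomial time and depends only on the chunks $y^t$ with $t\in F$.

**Proposition 5.** Fix a message $m$ and a causal channel. With high probability, $m\in\mathcal L_F$ for every $F\subseteq[T]$ satisfying
$$\sum_{t\in F}\operatorname{cap}(e_t)\ge(R+2\eta)T. \tag{4}$$

*Proof.* There are constantly many sets $F$, so fix one. Compute deficits in the actual forest from the actual transmitted and received strings, ignoring levels outside $F$. Call an internal node *saturated* if its deficit is zero. Let $\sigma_t$ be the fraction of $V_t$ that is saturated.

*Many nodes are saturated.* Let $D_t=\sum_{v\in V_t}\Delta(v)$. Taking the maximum with zero in (2) has no effect at an unsaturated node. At a saturated node it adds at most $wB^t$. By convexity of $\operatorname{cap}$,
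$$D_t\le D_{t-1}-\frac nT\,\mathbf 1_{t\in F}\operatorname{cap}(e_t)+\frac nT\,\sigma_t .$$
We have $D_0=\theta M_0=(R+\eta)n$ and $D_T\ge0$. So (4) implies
$$\sum_{t=1}^T\sigma_t\ge\eta T. \tag{5}$$

*Saturated nodes cover almost all leaves.* For $v\in V_t$, let $g_t(v)$ be the fraction of leaves below $v$ that have no saturated ancestor at a level up to $t$. Let $\mu_t$ be the mean of $g_t$, so $\mu_0=1$. If $v$ is saturated, then $g_t(v)=0$. Otherwise $g_t(v)=\bar g_{t-1}(v)$.

Because the channel is causal, $g_{t-1}$ is determined by the coins of the rounds before $t$. It is therefore independent of the shifts of round $t$, and Lemma 3 applies. With high probability, for every $t$,
$$\mu_t=\frac1{M_t}\sum_{v\in V_t\text{ unsaturated}}\bar g_{t-1}(v)\le(1-\sigma_t)\mu_{t-1}+3\lambda .$$
This holds however the channel selects the saturated nodes in round $t$, since Lemma 3 bounds a sum of absolute deviations. Together with (5), it gives
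$$\mu_T\le e^{-\eta T}+3\lambda T\le\eta/4 .$$

The true assignment is plausible on the tree below any saturated node. So all but an $\eta/4$ fraction of the leaves have their true values in their lists. Allowing for padding, the outer codeword of $m$ misses its lists in at most an $\eta/2$ fraction of coordinates. Hence $m\in\mathcal L_F$. ∎

### 3.2 Fresh seeds separate the true message from any fixed rival

For a message $m'$ and a node $v\in V_t$, the *possible blocks of $m'$ at $v$* are the strings
$$\Phi_v\big(u',(s',E_t(m')[v,s'])\big).$$
Here $s'\in[S]$, and $u'$ is the restriction of $u(m')$ to the leaves of any candidate tree rooted at $v$.

For a string $\xi=(\xi_v)_{v\in V_t}$ of length $n/T$, let $d_t(m',\xi)$ be the average over $v$ of the relative distance from $\xi_v$ to the nearest possible block. It is computable in polynomial time and is 1-Lipschitz in $\xi$. Write $d_t(m')=d_t(m',y^t)$. The true message always satisfies $d_t(m)\le e_t$.

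Put $\beta=2\eta^2/(TwB^T)$.

**Lemma 6.** Fix $m'\ne m$, a round $t$, all the shifts, and a string $e$ of length $n/T$. With probability at least $1-2^{-\beta n}$ over the seeds of round $t$,
$$d_t(m',x^t\oplus e)\ge\tfrac12-3\eta .$$

*Proof.* Call a pair $(v,s)\in V_t\times[S]$ *bad* if either of the following holds:

- $E_t(m)[v,s]=E_t(m')[v,s]$;
- $z=(s,E_t(m)[v,s])$ is one of the exceptional values in Lemma 4(2) for $\Phi_v$ and $(u(m)_v,u',e_v)$, for one of the at most $K$ possible $u'$.

At most a fraction $\eta+KJ/S\le2\eta$ of the pairs are bad.

Suppose $(v,s_v)$ is not bad. Every value $z'=(s',E_t(m')[v,s'])$ then differs from the transmitted $z$. So every possible block of $m'$ is at distance at least $1/2-\eta$ from $x_v\oplus e_v$.

By Hoeffding's inequality, at most a $3\eta$ fraction of the pairs $(v,s_v)$ are bad, except with probability $e^{-2\eta^2M_t}\le2^{-\beta n}$. Finally, $(1-3\eta)(1/2-\eta)\ge1/2-3\eta$. ∎

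When $e=0$, the conclusion of the lemma implies, whatever the channel does,
$$d_t(m')\ge\tfrac12-3\eta-e_t. \tag{6}$$

## 4. Proof of Theorem 1

We may assume that the claimed rates are positive. For (a), (c) and (d), choose $\eta$ small and $R$ rational with
$$1-H(p)-\varepsilon+2\eta\le R\le1-H(p)-4\eta .$$
The code then has the required rate. Since $\sum_te_t\le pT$, convexity gives
$$\sum_{t=1}^T\operatorname{cap}(e_t)\ge(R+4\eta)T. \tag{7}$$

In all parts, write $\mathcal L_t=\mathcal L_{\{1,\dots,t\}}$. Let $t^*$ be the least $t$ for which $\{1,\dots,t\}$ satisfies (4), or $\infty$ if there is none. We assume throughout that the conclusion of Proposition 5 holds.

### (a) List decoding

Output $\mathcal L_T$. It contains $m$ by (7).

### (b) Unique decoding at the causal capacity

We follow the strategy of [CJL]: list-decode a prefix, then test the candidates on the suffix. Since $C$ is continuous, we can choose $\eta$ and $R$ so that $p'=p+4\eta<1/4$ and
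$$C(p)-\varepsilon+2\eta\le R\le C(p')-2\eta .$$

**Decoder.** For $t=1,2,\dots,T$, look for $m'\in\mathcal L_t$ with $\sum_{i>t}d_i(m')\le(T-t)/4$. Output the first one found.

We claim that every $t\in\{0,\dots,T\}$ with $t<t^*$ satisfies
$$\sum_{i>t}e_i\le\frac{T-t}4-4\eta T. \tag{8}$$
For $t=0$, this follows from $p'<1/4$. Suppose it fails for some $t>0$. Put $\alpha=t/T$, and let $z$ be the average of $e_1,\dots,e_t$. The error budget gives $\alpha z<p'-(1-\alpha)/4$, which rearranges to
$$\alpha(1-4z)>1-4p' .$$
In particular $z<p'$. Therefore
$$\frac1T\sum_{i\le t}\operatorname{cap}(e_i)\ge\alpha(1-H(z))\ge(1-4p')\frac{1-H(z)}{1-4z}\ge C(p')\ge R+2\eta .$$
This contradicts $t<t^*$ and proves the claim.

Inequality (8) is false at $t=T$, so $t^*\le T$. Applying (8) at $t^*-1$ and using $\eta T\ge1$, we conclude that
$$\sum_{i>t}e_i\le\frac{T-t}4-3\eta T\qquad\text{for all }t\le t^*. \tag{9}$$
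At time $t^*$, the true message is in the list and passes the test.

For $i>t$, the list $\mathcal L_t$ does not depend on the seeds of round $i$. By Lemma 6 and a union bound, with high probability (6) holds in round $i$ for all $i>t$ and all $m'\in\mathcal L_t\setminus\{m\}$. For $1\le t\le t^*$, inequality (9) then gives
$$\sum_{i>t}d_i(m')\ge(T-t)\big(\tfrac12-3\eta\big)-\frac{T-t}4+3\eta T>\frac{T-t}4 .$$
So no wrong message passes by time $t^*$, and the decoder outputs $m$.

### (c) Linear space

Require also $3\eta<1/2-2p$, and take $\delta\le\beta/2$. Put $F_t=[T]\setminus\{t\}$.

**Decoder.** Output a message $m'\in\bigcap_t\mathcal L_{F_t}$ with $\frac1T\sum_td_t(m')\le p$.

Each $F_t$ satisfies (4), by (7) and $\eta T\ge1$. So the true message qualifies.

Fix $t$, and fix all coins except the seeds of round $t$. This fixes every transmitted chunk other than $x^t$, and every received chunk before $y^t$. The received chunks after $y^t$ are determined by the channel's state at the end of round $t$. So, as the seeds vary, $\mathcal L_{F_t}$ stays inside a fixed set of at most $L2^{\delta n}$ messages.

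Apply Lemma 6 to each wrong message in that set. Except with probability $L2^{-\beta n/2}$, inequality (6) holds for all $m'\in\mathcal L_{F_t}\setminus\{m\}$. Hence, with high probability, every wrong message in the intersection satisfies (6) in every round. For such a message,
$$\frac1T\sum_td_t(m')\ge\tfrac12-3\eta-p>p ,$$
so it is rejected.

### (d) Delayed and additive channels

Require also $T\ge1/\gamma$. The error pattern $x^t\oplus y^t$ is then determined before round $t$.

**Decoder.** Output a message $m'$ such that, for some $t\ge2$, we have $m'\in\mathcal L_{t-1}$ and $d_t(m')<1/2-3\eta$.

Condition on the rounds before $t$, and apply Lemma 6 with $e$ equal to the error pattern of round $t$. With high probability, no wrong message qualifies.

By (7), $t^*\le T$. By minimality of $t^*$,
$$\sum_{i\le t^*}\operatorname{cap}(e_i)<(R+2\eta)T+1\le(R+3\eta)T .$$
By (7) again, some $t>t^*$ has $\operatorname{cap}(e_t)>\eta$. Since $\operatorname{cap}(1/2-3\eta)\le36\eta^2\le\eta$, we get $d_t(m)\le e_t<1/2-3\eta$. Also $m\in\mathcal L_{t-1}$, so $m$ qualifies.

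In each part the failure probability is $2^{-\Omega(n)}$. Decreasing $\delta$ if necessary proves Theorem 1. ∎

## 5. Arbitrary channels

Notation in this section is independent of Sections 2–4. Theorem 2 follows from a soft-decision decoder for Reed–Solomon codes.

**Theorem 7.** Fix $R\in(0,1)$. Let $q$ be prime, $k=\lceil Rq\rceil$, and $\ell\ge2$. For each $\alpha\in\mathbb F_q$, let $\pi_\alpha:\mathbb F_q\to[0,1]$ satisfy $\sum_z\pi_\alpha(z)\le1$. In deterministic time
$$\exp\!\big(\ell^{1/(1-R)}(\log(\ell q))^{O(1)}\big)$$
one can output a list containing every $f\in\mathbb F_q[X]$ of degree less than $k$ with
$$\prod_\alpha\pi_\alpha(f(\alpha))\ge\ell^{-q}. \tag{10}$$

*Proof of Theorem 2 from Theorem 7.* Put $\pi_\alpha(z)=p^j(1-p)^{b-j}$, where $j$ is the number of positions in which the binary expansion of $z$ differs from the received block at $\alpha$. For a codeword within distance $pn$, the product in (10) is at least $2^{-nH(p)}$. So take $\ell=2^{bH(p)}\le(2q)^{H(p)}$, and discard the outputs that are too far from the received word. ∎

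The proof of Theorem 7 uses the *hidden-derivative* interpolation method of Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ]. Jeronimo [J] applied that method to list recovery with input lists of constant size. Choosing multiplicities according to reliability goes back to Koetter and Vardy [KV].

Here $\ell$ is polynomial in $q$, and reaching binary capacity requires the exact exponent $1/(1-R)$. We obtain it from the counting lemma below, together with multiplicities proportional to *log*-likelihoods.

Let $d$ be the least positive integer with
$$d^{1-R}>2e^6(\ln d+3)\,\ell. \tag{11}$$
Then $d=O\big((\ell\ln\ell)^{1/(1-R)}\big)$. Put $\Lambda=\ln d+3$ and $r=\lceil2d\ln d\rceil$, and note that $d\ge2\Lambda$.

We give an algorithm that runs in time $q^{O(d\log d)}$, which suffices. If $d(\Lambda+1)\ge q$, exhaustive search already achieves this. So assume $d(\Lambda+1)<q$.

### 5.1 Choosing the monomials

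For a finitely supported sequence $c=(c_1,c_2,\dots)$ of nonnegative integers, define its *weight* to be $\sum_jjc_j$, and put $|c|=\sum_jc_j$. Let $P(W)$ be the number of sequences of weight at most $W$, with $P(W)=0$ for $W<0$.

These sequences are integer partitions, so $P(W)=e^{O(\sqrt W)}$. We can therefore fix an integer $W\ge0$ that maximizes $P(W)e^{-W/d}$. For every integer $s$, positive or negative,
$$P(W+s)\le e^{s/d}P(W). \tag{12}$$
Let $\mathcal B$ be the set of sequences of weight at most $W$ that have $|c|<d\Lambda$ and $c_j=0$ for all $j>r$.

**Lemma 8.** $|\mathcal B|\ge P(W)/(2\Lambda)$.

*Proof.* Choose $c$ uniformly among the sequences of weight at most $W$. By (12),
$$\Pr[c_j\ge i]=\frac{P(W-ij)}{P(W)}\le e^{-ij/d}.$$
Consequently
$$\mathbb E|c|\le\sum_{j\ge1}\frac1{e^{j/d}-1}\le\sum_{j\le d}\frac dj+2\sum_{j>d}e^{-j/d}\le d(\ln d+2)=d(\Lambda-1).$$
By Markov's inequality, $|c|<d\Lambda$ with probability at least $1/\Lambda$. The probability that $c_j>0$ for some $j>r$ is at most $de^{-r/d}\le1/d\le1/(2\Lambda)$. ∎

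Since $|\mathcal B|\le2^{r+d\Lambda}$, the lemma gives $P(W)=2^{O(d\log d)}$. Since $P(W)e^{-W/d}\ge P(0)=1$, it also gives $W=O(d^2\log d)$. So $W$ and $\mathcal B$ can be computed within the time bound.

### 5.2 Interpolation

Define the Hasse derivatives of $f$ by $f(X+T)=\sum_jf^{[j]}(X)T^j$. For $Q\in\mathbb F_q[X,Y_0,\dots,Y_r]$, write
$$Q[f]=Q(X,f,f^{[1]},\dots,f^{[r]}).$$
We seek a nonzero $Q$ in the span of the monomials
$$X^iY_0^{c_0}Y_1^{c_1}\cdots Y_r^{c_r},\qquad 0\le i<qd,\quad0\le c_0<d,\quad c\in\mathcal B .$$
By Lemma 8, there are at least $qd^2P(W)/(2\Lambda)$ unknown coefficients. Each monomial has total degree less than $d(\Lambda+1)$ in the variables $Y_j$. For $\deg f<k$ we have $\deg f<Rq$, and hence
$$\deg Q[f]<qd+d(\Lambda+1)Rq\le qd(R\ln d+5). \tag{13}$$

Define multiplicities
$$m_\alpha(z)=\max\Big\{0,\ \big\lceil d\ln\big(e^5d^R\ell\,\pi_\alpha(z)\big)\big\rceil\Big\},$$
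with $m_\alpha(z)=0$ when $\pi_\alpha(z)=0$. For each pair $(\alpha,z)$, we impose linear conditions that force $Q[f]$ to vanish to order $m_\alpha(z)$ at $\alpha$ whenever $f(\alpha)=z$.

To do this, write $f(\alpha+T)=\sum_{h\ge0}a_hT^h$ with $a_0=z$. Treat $a_1,a_2,\dots$ as indeterminates, and give $a_h$ weight $h$. Then
$$f^{[j]}(\alpha+T)=\sum_{i\ge0}\binom{j+i}{j}a_{j+i}T^i. \tag{14}$$
It follows that the coefficient of $T^s$ in $Q[f](\alpha+T)$ is a polynomial in $a_1,a_2,\dots$ of weight at most $W+s$. Requiring it to vanish identically imposes at most $P(W+s)$ homogeneous linear conditions on $Q$.

Impose these conditions for all $0\le s<m$, where $m=m_\alpha(z)$. If $m>0$, then by (12) their number is at most
$$P(W)\sum_{s=0}^{m-1}e^{s/d}\le P(W)\,d\,e^{m/d}\le e^6d^{1+R}\ell\,\pi_\alpha(z)P(W).$$
Summing over $\alpha$ and $z$ gives at most $e^6qd^{1+R}\ell P(W)$ conditions. By (11), this is less than the number of unknowns. So a nonzero solution $Q$ exists, and linear algebra finds it in time $q^{O(1)}2^{O(d\log d)}$.

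If $f$ satisfies (10), then $Q[f]$ has at least
$$\sum_\alpha m_\alpha(f(\alpha))\ge d\sum_\alpha\ln\big(e^5d^R\ell\,\pi_\alpha(f(\alpha))\big)\ge qd(R\ln d+5)$$
zeros, counted with multiplicity. By (13), $Q[f]=0$.

### 5.3 Solving the differential equation

The last step is Kopparty's root-finding argument [K], included for completeness.

**Lemma 9.** All $f\in\mathbb F_q[X]$ of degree less than $k$ with $Q[f]=0$ can be listed in time $q^{O(d\log d)}$.

*Proof.* Put $Q_0=Q$. While $Q_i$ involves one of the variables $Y_j$, let $j_i$ be the largest such index and put $Q_{i+1}=\partial Q_i/\partial Y_{j_i}$. The total degree in the $Y_j$ is below the characteristic $q$, so every $Q_i$ is nonzero. After fewer than $q$ steps we reach a nonzero polynomial in $X$ alone.

For each solution $f$ there is therefore an $i$ with $Q_i[f]=0$ and $Q_{i+1}[f]\ne0$. The bound (13) also applies to $Q_{i+1}[f]$ and is less than $q^3$. So some $\xi\in\mathbb F_{q^3}$ has $Q_{i+1}[f](\xi)\ne0$.

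Put $j=j_i$ and write $f(\xi+T)=\sum_ha_hT^h$. By (14), for $s\ge1$ the coefficient of $T^s$ in $Q_i[f](\xi+T)$ equals
$$\binom{j+s}{j}\,Q_{i+1}[f](\xi)\,a_{j+s}+(\text{a polynomial in }a_0,\dots,a_{j+s-1}).$$
The value $Q_{i+1}[f](\xi)$ depends only on $\xi,a_0,\dots,a_j$. The binomial coefficient is nonzero whenever $j+s<k\le q$. Hence $(i,\xi,a_0,\dots,a_j)$ determines the remaining coefficients one at a time.

There are $q^{O(r)}$ such tuples. Try them all, and keep the resulting polynomials that lie in $\mathbb F_q[X]$ and solve the equation. ∎

This proves Theorem 7, and hence Theorem 2.

### 5.4 Constant list size, and sharpness

A standard hashing step reduces the list size, at the cost of explicitness.

**Corollary 10.** Fix $p\in(0,1/2)$ and $0<\varepsilon<1-H(p)$. For infinitely many $n$, a randomized polynomial-time algorithm constructs a binary code of rate at least $1-H(p)-\varepsilon$ with polynomial-time encoding. With probability $1-2^{-\Omega(n)}$, the code is list-decodable from every pattern of $pn$ errors with list size $\lceil8/\varepsilon\rceil$, in time $\exp(n^{1-\varepsilon/2+o(1)})$.

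*Proof.* Take the code of Theorem 2 with $R=1-H(p)-\varepsilon/2$, so that $H(p)/(1-R)\le1-\varepsilon/2$. Let $L=\lceil8/\varepsilon\rceil$. Draw an $L$-wise independent hash function $h$ with $\lceil\varepsilon n/4\rceil$ output bits. Encode a message $m$ by the codeword of $(m,h(m))$.

A fixed ball of radius $pn$ contains $2^{o(n)}$ codewords of the original code. The probability that $L$ of them lie in the subcode is at most $2^{o(n)}2^{-\varepsilon nL/4}\le2^{-2n+o(n)}$. Take a union bound over the $2^n$ balls. To decode, run the algorithm of Theorem 2 and check the hash values. ∎

**Remark.** The exponent in Theorem 7 is sharp at $R=1/2$. For $t\le(q+1)/2$, the $2^t$ polynomials $\sum_{i=1}^t\pm(X+i)^{(q-1)/2}$ are distinct, because the summands are linearly independent. Each summand takes values in $\{0,\pm1\}$. By Hoeffding's inequality, at least half of these polynomials take all their values in an interval of length $\ell=O(\sqrt{t\log q})$ around zero. Taking each $\pi_\alpha$ uniform on that interval gives $2^{\Omega(\ell^2/\log q)}$ solutions of (10). So polynomial list size in Theorem 2 would require either a different code or an argument specific to Hamming balls.
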